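# The homotopy type conjecture for wild character varieties of reductive groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the dual boundary complex of each component of a generic wild character variety is homotopy equivalent to a sphere, provided that the formal monodromies are of Levi type and one puncture is toral. The reductive group, the genus and the number of punctures are arbitrary, and the poles may be ramified. The main geometric input is a decomposition of a space of Stokes data into products of tori and affine spaces. We also show that each component contains a dense torus, and that the dual complex of any dlt log Calabi–Yau compactification is a piecewise linear sphere.

**Contents.** 1. Introduction. 2. Boundary complexes and motives. 3. Stokes data. 4. Cellular decompositions. 5. The boundary of a wild character variety.

## 1. Introduction

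### 1.1. Geometry of wild character varieties

Wild character varieties classify the monodromy and Stokes data of meromorphic connections on a compact Riemann surface, with a complex reductive structure group $G$. They are the phase spaces of the Painlevé equations and their generalizations, and they form the Betti side of wild non-abelian Hodge theory. Their construction and history can be found in [Bo14, BY].

This paper concerns their geometry at infinity. At each puncture one fixes an irregular type, with centralizer $H\subset G$, and a conjugacy class of formal monodromies. We use three conditions, made precise in Definitions 3.3 and 3.5.

- A puncture may be of *Levi type*. For a tame or unramified pole, this says that the formal monodromy is semisimple and that its centralizer in $H$ is a Levi subgroup.
- It is *toral* if this Levi subgroup is a torus. A pole of any positive rational slope with regular semisimple leading coefficient is toral, whatever its formal monodromy.
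- The data are *generic* if all automorphism groups are finite modulo the center of $G$.

Throughout the introduction, the data are generic, all punctures are of Levi type, and at least one is toral. The wild character stack $\mathcal M$ is then the quotient of a smooth affine variety $Y$ by a torus. We write $M$ for its coarse space.

**Theorem 1.1** (Theorem 4.7). *For some $m\ge0$, the variety $Y\times\mathbb A^m$ has a filtrable decomposition into cells $\mathbb G_m^a\times\mathbb A^b$, all of which satisfy $a+2b=\dim Y+2m$.*

For tame character varieties of $\mathrm{GL}_n$, such decompositions are due to Mellit [Me], with refinements by Su [Su23]. They were carried over to tame character varieties of reductive groups by de Amorin and Su; see [Su26, §1.3]. Ramified poles present a further difficulty. Their formal monodromy need not normalize a Borel subgroup, and the Stokes groups met in one turn need not fill up a unipotent radical. We deal with this by a normal form for Stokes data (Proposition 3.9).

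**Theorem 1.2** (Theorem 5.1). *Every connected component of $M$ contains a dense open algebraic torus. In particular, it is rational.*

### 1.2. Application: the homotopy type conjecture

The dual boundary complex $\mathbb D\partial\mathcal M$ records how the boundary divisors of a normal crossings compactification intersect. The geometric P=W conjecture of Katzarkov, Noll, Pandit and Simpson [KNPS, Si] compares it with the sphere at infinity of the Hitchin base. Its purely algebraic part, called the homotopy type conjecture or the weak geometric P=W conjecture, predicts that it is a homotopy sphere.

**Theorem 1.3** (Theorem 5.2). *Let $\mathcal M^\circ$ be a connected component of $\mathcal M$, of dimension $d$. Then $\mathbb D\partial\mathcal M^\circ$ is homotopy equivalent to $S^{d-1}$.*

In the presence of irregular singularities, the conjecture was proved for the Painlevé spaces by Némethi and Szabó [NS, Sz], and for $\mathrm{GL}_n$ on the sphere with a single pole by Su [Su21]. In the tame case, Su [Su23] proved it for $\mathrm{GL}_n$ with one regular semisimple monodromy, and remarked that his strategy also applies to wild character varieties.

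The recent paper [GPW] proves a corrected form of the geometric P=W conjecture for tame character varieties of all reductive groups. We therefore claim no novelty when all punctures are tame. That paper also finds boundary complexes of homotopy type $\mathbb{RP}^{4a-1}$ for the adjoint group of $\mathrm{Sp}_{4a+2}$. Some restriction on the local data is thus necessary for general $G$.

For log Calabi–Yau compactifications one expects a homeomorphism, cf. [MMS]. We obtain this as well.

**Corollary 1.4** (Corollary 5.3). *The dual complex of any projective dlt log Calabi–Yau compactification of a component of $M$ is PL homeomorphic to $S^{d-1}$.*

### 1.3. Future directions

We do not compare the sphere in Theorem 1.3 with the wild Hitchin map. Nor do we construct the compactifications to which Corollary 1.4 applies. Our method also leaves open the case of non-generic data, of punctures which are not of Levi type, and of surfaces without a toral puncture. The examples in [GPW] suggest that finite quotients of spheres will appear in this greater generality.

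### 1.4. Outline

Section 2 explains how to recover the integral cohomology of a boundary complex from a decomposition as in Theorem 1.1. The use of motives for this purpose goes back to Gillet–Soulé [GS] and, for character varieties, to Su [Su23]. Since $\mathcal M$ is in general an orbifold, we compute on $Y$ and then remove the torus by a suspension argument.

In Section 3 we recall Stokes data and prove the normal form at a pole. Section 4 contains the proof of Theorem 1.1. It uses the folding procedure of Deodhar [De], applied to the surface relation as in [Me]. The remaining results are deduced in Section 5.

## 2. Boundary complexes and motives

**Notation 2.1.** All varieties and stacks are of finite type over $\mathbb C$, and Deligne–Mumford stacks are separated. We put $S^{-1}=\varnothing$. We will use that an injective endomorphism of a smooth irreducible variety is an automorphism. This follows from [Ax] and Zariski's main theorem.

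### 2.1. Recollections

Let $\mathcal M$ be a smooth connected Deligne–Mumford stack which is a quotient stack and has quasi-projective coarse space. By [Kr, Theorem 5.3] and resolution of singularities, it has a smooth proper Deligne–Mumford compactification $\overline{\mathcal M}$ with projective coarse space and simple normal crossings boundary.

The complex $\mathbb D\partial\mathcal M$ has one $j$-simplex for each connected component of an intersection of $j+1$ boundary divisors. Its dimension is at most $\dim\mathcal M-1$. By Harper [Ha, Theorem 1.2], all smooth proper Deligne–Mumford compactifications with normal crossings boundary give the same homotopy type.

**Definition 2.2.** A finite partition of a variety into locally closed subvarieties is *filtrable* if its members can be ordered so that the union of each initial segment is closed.

Filtrable decompositions are stable under products, preimages and filtrable refinement of the pieces.

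For a variety $p\colon Z\to\operatorname{Spec}\mathbb C$, let $\mathsf h_c(Z)=p_!\mathbb Z$, an object of the category of motives over $\mathbb C$ with integral coefficients. We need the following standard facts. We refer to [CHS, §2] for them, and for the technique of computing integral motives along filtrable cellular decompositions.

1. A closed subvariety $Z'\subset Z$ gives a fiber sequence $\mathsf h_c(Z\setminus Z')\to\mathsf h_c(Z)\to\mathsf h_c(Z')$.
2. The assignment $\mathsf h_c$ takes products to tensor products. We have $\mathsf h_c(\mathbb A^1)=\mathbb Z(-1)[-2]$ and $\mathsf h_c(\mathbb G_m)=\mathbb Z[-1]\oplus\mathbb Z(-1)[-2]$.
3. The mapping complex $\operatorname{Map}(\mathbb Z,\mathbb Z(-i))$ vanishes for $i>0$. For smooth proper $Z$, the complex $\operatorname{Map}(\mathbb Z,\mathsf h_c(Z))$ is $\mathbb Z^{\pi_0(Z)}$, placed in degree $0$.

Let $Y$ be a smooth connected variety with a simple normal crossings compactification $\overline Y$. Let $D^{(j)}$ be the disjoint union of the $j$-fold intersections of boundary divisors. By localization, $\mathsf h_c(Y)$ is the total complex of
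$$\mathsf h_c(\overline Y)\to\mathsf h_c(D^{(1)})\to\mathsf h_c(D^{(2)})\to\cdots.$$
By (3), applying $\operatorname{Map}(\mathbb Z,-)$ gives the augmented cochain complex of $\mathbb D\partial Y$. Hence
$$H^j\operatorname{Map}(\mathbb Z,\mathsf h_c(Y))=\widetilde H^{j-1}(\mathbb D\partial Y,\mathbb Z).\tag{2.1}$$

### 2.2. A motivic computation

**Proposition 2.3.** *Let $Y$ be a smooth connected variety of dimension $\delta$. Suppose that $Y\times\mathbb A^m$ has a filtrable decomposition into cells $\mathbb G_m^a\times\mathbb A^b$ with $a+2b=\delta+2m$. Then:*

1. *The complex $\mathbb D\partial Y$ has the integral cohomology of $S^{\delta-1}$.*
2. *The open cell is $Y_0\times\mathbb A^m$ for an open subvariety $Y_0\cong\mathbb G_m^\delta$ of $Y$. The invariant volume form on $Y_0$ extends to a regular form on $Y$.*

*Proof.* A cell has dimension $a+b=\delta+2m-b$. Hence $b\ge m$, with equality exactly for the unique dense cell $E\cong\mathbb G_m^\delta\times\mathbb A^m$.

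Put $\Gamma(Z)=\operatorname{Map}(\mathbb Z,\mathsf h_c(Z)(m)[2m])$. By (2) and (3) above, $\Gamma$ vanishes on every cell with $b>m$, and $\Gamma(E)=\mathbb Z[-\delta]$. Applying (1) along the filtration gives
$$\operatorname{Map}(\mathbb Z,\mathsf h_c(Y))=\Gamma(Y\times\mathbb A^m)=\mathbb Z[-\delta].$$
The first claim now follows from (2.1).

By Hodge theory, $\operatorname{Gr}^W_{2\delta}H^\delta(Y,\mathbb C)=\widetilde H_{\delta-1}(\mathbb D\partial Y,\mathbb C)$; see [Pa]. This space is nonzero and of type $(\delta,\delta)$. Thus $F^\delta H^\delta(Y,\mathbb C)\neq0$, which means that $Y$ carries a nonzero regular $\delta$-form $\Omega$ with logarithmic poles at infinity.

The pullback of $\Omega$ to $E$ is nonzero and logarithmic. It is therefore a scalar multiple of $d\log t_1\wedge\dots\wedge d\log t_\delta$. The kernel of this form is the relative tangent bundle both of $E\to Y$ and of $E\to\mathbb G_m^\delta$. So $E\to Y$ factors through a map $\iota\colon\mathbb G_m^\delta\to Y$.

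For each $t$, the inclusion $\{t\}\times\mathbb A^m\to\{\iota(t)\}\times\mathbb A^m$ is injective, hence bijective. It follows that $\iota$ is injective, hence an open immersion, and that $E$ is the preimage of its image. ∎

### 2.3. Torus bundles and fundamental groups

**Lemma 2.4.** *Let $\mathcal M$ be as in Section 2.1, and let $Y\to\mathcal M$ be a $\mathbb G_m^r$-torsor. Then $\mathbb D\partial Y$ is homotopy equivalent to the join $\mathbb D\partial\mathcal M*S^{r-1}$.*

*Proof.* The torsor is given by $r$ line bundles. They extend to line bundles $\mathcal L_i$ on the smooth stack $\overline{\mathcal M}$, by taking double duals of coherent extensions. The fiber product of the bundles $\mathbb P(\mathcal L_i\oplus\mathcal O)$ is then a smooth proper Deligne–Mumford compactification of $Y$.

Its boundary consists of the preimages of the boundary divisors of $\overline{\mathcal M}$, together with a zero divisor and an infinity divisor for each $i$. Its dual complex is the join of $\mathbb D\partial\mathcal M$ with $r$ copies of $S^0$. We conclude by Harper's theorem. ∎

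**Lemma 2.5.** *Let $\mathcal M$ be as in Section 2.1, with affine coarse space $M$ of dimension at least $3$. Suppose that $\mathbb D\partial\mathcal M$ is connected. Then $\pi_1(\mathbb D\partial\mathcal M)$ is a quotient of $\pi_1(M_{\mathrm{reg}})$.*

*Proof.* Let $\overline M$ be the coarse space of $\overline{\mathcal M}$, a normal projective variety, and put $\partial=\overline M\setminus M$. After blowing up strata, we may assume that $\mathbb D\partial\mathcal M$ is the nerve of the cover of $\partial$ by its irreducible components. These are connected, so the natural map $\partial\to\mathbb D\partial\mathcal M$ is surjective on $\pi_1$. It extends to a neighborhood of $\partial$, since the pair $(\overline M,\partial)$ can be triangulated.

Choose a closed embedding $M\subset\mathbb C^N$. For $\rho\gg0$, this neighborhood contains the open set
$$O=\partial\cup\{x\in M:\|x\|>\rho\}.$$

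We use the Lefschetz theorem of [GM, Part II, Theorem 1.1]. For a smooth connected locally closed $Z\subset\mathbb P^N$ and a sufficiently small metric neighborhood $H_\varepsilon$ of any hyperplane, it says that $\pi_i(Z\cap H_\varepsilon)\to\pi_i(Z)$ is bijective for $i<\dim Z-1$. Apply this to $M_{\mathrm{reg}}$ and the hyperplane at infinity. We find that $O\cap M_{\mathrm{reg}}$ is connected and has the same fundamental group as $M_{\mathrm{reg}}$.

The map $\pi_1(O\cap M_{\mathrm{reg}})\to\pi_1(O)$ is surjective because $O$ is normal. The map $\pi_1(O)\to\pi_1(\mathbb D\partial\mathcal M)$ is surjective because $O$ contains $\partial$. ∎

## 3. Stokes data

**Notation 3.1.** We fix a connected reductive group $G$ with maximal torus $T$, roots $\Phi$ and Weyl group $W=N_G(T)/T$. We write $G'$ for the derived group, and put $T'=T\cap G'$, $\overline T=T/Z(G)$ and $r=\dim T'$.

A *chamber* is a system of positive roots $\Pi\subset\Phi$. It determines a maximal unipotent subgroup $U_\Pi$. For two chambers we put
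$$U(\Pi,\Pi')=U_\Pi\cap U_{-\Pi'},$$
the group with roots $\Pi\setminus\Pi'$. We freely use that a unipotent subgroup normalized by $T$ is, as a variety, the product of its root groups in any order.

### 3.1. Definitions and basic properties

We follow [Bo14] and, for ramified poles, [BY].

**Definition 3.2.** An *irregular type* is an expression $Q=\sum_{i=1}^pA_iz^{-\kappa_i}$, with $A_i\in\operatorname{Lie}T$ and rational numbers $\kappa_1>\dots>\kappa_p>0$, such that
$$H(\partial)=\{h\in G:\operatorname{Ad}(h)A_i=e^{2\pi\sqrt{-1}\kappa_i}A_i\text{ for all }i\}$$
is nonempty. It is *tame* if $p=0$, and *unramified* if all $\kappa_i$ are integers.

Let $H_i$ be the centralizer of $A_1,\dots,A_i$. This gives Levi subgroups $G=H_0\supset\dots\supset H_p=H$. The set $H(\partial)$ is a coset of $H$ and normalizes each $H_i$.

A root has *level* $i$ if it is a root of $H_{i-1}$ but not of $H_i$. Such a root $\alpha$ *supports* $\theta\in\mathbb R$ if
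$$\alpha(A_i)\,e^{-\sqrt{-1}\kappa_i\theta}\in\mathbb R_{<0}.$$
The roots supporting $\theta$ are the roots of a unipotent group $\operatorname{Sto}_\theta$. Those of level $i$ define a subgroup $\operatorname{Sto}^i_\theta\subset H_{i-1}$, which is normalized by $H_i$. We write $\theta_1<\dots<\theta_s$ for the supported directions in $[0,2\pi)$, and put $\theta_{s+1}=2\pi$.

**Definition 3.3.** A *local datum* is an irregular type together with an $H$-conjugacy class $\mathcal C\subset H(\partial)$. It is of *Levi type* if there are an element $h_0\in\mathcal C\cap N_G(T)$ and a parabolic subgroup of $H$, with Levi factor $L\supset T$ and unipotent radical $V_H$, such that:

1. $h_0$ normalizes $V_H$ and centralizes the derived group of $L$;
2. the centralizer of $h_0$ in $H$ is contained in $L$.

It is *toral* if one can take $L=T$.

**Example 3.4.** If $Q$ is unramified, then $H(\partial)=H$. Any semisimple class whose centralizer in $H$ is a Levi subgroup is then of Levi type. If $H=T$, for instance if $A_1$ is regular, then $H(\partial)\subset N_G(T)$ and every class is toral.

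To a local datum we attach the $G$-variety and equivariant map
$$\mathcal A=G\times^H\Big(\mathcal C\times\prod_{j=1}^s\operatorname{Sto}_{\theta_j}\Big),\qquad\mu[\gamma,h,S]=\gamma\,hS_s\cdots S_1\,\gamma^{-1}.$$
Suppose the datum is of Levi type. By (1), the $L$-conjugacy class of $h_0$ equals its $T$-conjugacy class $\mathcal C_T\subset N_G(T)$, which is a coset of a subtorus. By (2), we have $\mathcal C=H\times^L\mathcal C_T$. Therefore
$$\mathcal A=G\times^L\mathcal S,\qquad\mathcal S=\mathcal C_T\times\prod_{j=1}^s\operatorname{Sto}_{\theta_j}.\tag{3.1}$$
In particular, $\mathcal A$ is smooth and affine.

**Definition 3.5.** Fix a genus $g\ge0$ and $k\ge1$ local data. Let $R\subset G^{2g}\times\mathcal A_1\times\dots\times\mathcal A_k$ be defined by
$$\prod_{i=1}^ga_ib_ia_i^{-1}b_i^{-1}\prod_{i=1}^k\mu(x_i)=1.$$
The *wild character stack* is $\mathcal M=[R/(G/Z(G))]$, and the *wild character variety* is $M=R/\!/G$. The data are *generic* if $G/Z(G)$ acts on $R$ with finite stabilizers.

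**Assumption 3.6.** From now on the data are generic, $R$ is nonempty, all local data are of Levi type, and the last one is toral.

For unramified types, genericity follows from the usual genericity condition on eigenvalues [Bo14, §9]. It is automatic if the element $h_0$ at the toral puncture has elliptic image in $W$. Indeed, every stabilizer is conjugate to a subgroup of the centralizer of $h_0$ in $T$.

Put $X=G^{2g}\times\mathcal A_1\times\dots\times\mathcal A_{k-1}$, and let $\mu\colon X\to G$ be the corresponding product. We define the affine $T$-scheme
$$Y=\{(x,y)\in X\times\mathcal S_k:\mu(x)\mu(y)=1\}.$$

**Lemma 3.7.** *The scheme $Y$ is smooth of pure dimension $\delta=\dim(X\times\mathcal S_k)-\dim G'$. We have $\mathcal M=[Y/\overline T]$. This is a smooth separated Deligne–Mumford stack, and its coarse space $M$ is the geometric quotient of $Y$.*

*Proof.* Each $\mathcal A_i$ is a quasi-Hamiltonian $G$-space with moment map $\mu$. It is the reduction, for the free action of $H$, of the fission space of [Bo14, BY]. Hence $X\times\mathcal A_k$ is quasi-Hamiltonian, with the product as moment map.

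The image of the differential of a moment map is the orthogonal complement of the Lie algebra of the stabilizer [AMM, Proposition 4.1]. By genericity, this image is $\operatorname{Lie}G'$ along $R$. The moment map takes values in a single coset of $G'$, so $R$ is smooth of codimension $\dim G'$.

By (3.1), we have $R=G\times^TY$. This gives the first two claims. Finally, a torus acting on an affine variety with finite stabilizers has closed orbits, acts properly, and has an affine geometric quotient. ∎

### 3.2. A normal form at a pole

Fix a local datum of Levi type. We first sort the Stokes multipliers by level, as in [Bo14, §7]. Each $S_j$ is uniquely a product $S_j^p\cdots S_j^1$ with $S^i_j\in\operatorname{Sto}^i_{\theta_j}$. The factors of level greater than $1$ lie in $H_1$, so they normalize the Stokes groups of level $1$. We can thus move all factors of level $1$ to the right, at the cost of conjugating them, and continue with the next level.

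After this $L$-equivariant change of coordinates on $\mathcal S$, we have
$$\mu=h\,\mathbf S^p\cdots\mathbf S^1,\qquad\mathbf S^i=S^i_s\cdots S^i_1.\tag{3.2}$$
We write $\mathbb S^i=\prod_j\operatorname{Sto}^i_{\theta_j}$ for the space of multipliers of level $i$.

Let $I$ be an interval contained in a half-open interval of length $\pi/\kappa_i$. Consider the roots of level $i$ which support a point of $I$. They are singled out by requiring $\alpha(A_i)$ to lie in a convex sector not containing $0$. Hence they are the roots of a unipotent group $V^i(I)$ normalized by $H_i$. We put
$$V^i_\theta=V^i([\theta-\pi/\kappa_i,\theta)).$$
This is the unipotent radical of a parabolic subgroup of $H_{i-1}$ with Levi factor $H_i$. The definition of $H(\partial)$ gives
$$h^{-1}V^i(I)h=V^i(I+2\pi)\qquad\text{for }h\in H_ih_0.\tag{3.3}$$

A root $\alpha$ of level $i$ supports $\theta$ exactly when $-\alpha$ supports $\theta-\pi/\kappa_i$. Consequently $V^i_{\theta_1}=V^i_0$ and $V^i_{\theta_{j+1}}=V^i((\theta_j-\pi/\kappa_i,\theta_j])$. We obtain a unique factorization
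$$V^i_{\theta_{j+1}}=\operatorname{Sto}^i_{\theta_j}\cdot\big(V^i_{\theta_{j+1}}\cap V^i_{\theta_j}\big).\tag{3.4}$$

The next lemma is related to the cross-section theorems of Steinberg and He–Lusztig [HL], and to the comparison of Stokes filtrations with Stokes multipliers [Bo21]. We give a direct proof.

**Lemma 3.8.** *There is a $T$-equivariant automorphism $(h,v,S)\mapsto(h,v',S')$ of $H_ih_0\times V^i_0\times\mathbb S^i$ such that*
$$v\,hS_s\cdots S_1\,v^{-1}=hS'_s\cdots S'_1\,v'.$$

*Proof.* We drop the index $i$ from $V^i$ and $\kappa_i$. Put $v_{s+1}=h^{-1}vh$, which lies in $V_{2\pi}$ by (3.3). For $j=s,\dots,1$, use (3.4) to write
$$v_{j+1}S_j=S_j'v_j,\qquad v_j\in V_{\theta_{j+1}}\cap V_{\theta_j}.$$
Set $v*S=S'$ and $\phi(v,S)=v_1\in V_0$. The required identity holds with $v'=\phi(v,S)v^{-1}$. This defines a $T$-equivariant endomorphism, and it suffices to prove that it is injective for fixed $h$.

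Uniqueness of the factorizations shows that $*$ is an action of $V_0$, and that
$$\phi(uv,S)=\phi(u,v*S)\,\phi(v,S).\tag{3.5}$$
We claim that, for $a\ge-\pi/\kappa$,
$$v\in V([a,0))\quad\Longrightarrow\quad\phi(v,S)\in V([a+2\pi,0)).\tag{3.6}$$
Here an empty interval gives the trivial group.

To prove this, we show that $v_j\in V([a+2\pi,\theta_j))$ by descending induction on $j$. The case $j=s+1$ is (3.3). If $a+2\pi>\theta_j$, then $v_{j+1}=1$ and so $v_j=1$. Otherwise $v_{j+1}S_j$ lies in the group
$$V([a+2\pi,\theta_j])=\operatorname{Sto}^i_{\theta_j}\cdot V([a+2\pi,\theta_j)),$$
which gives the induction step. Since no direction in $[0,\theta_1)$ is supported, the case $j=1$ yields (3.6).

Now suppose that $(uv,S)$ and $(u,\widetilde S)$ have the same image. Then $\widetilde S=v*S$, and (3.5) gives $\phi(v,S)=v$. Starting from $a=-\pi/\kappa$ and applying (3.6) repeatedly, we find $v=1$. ∎

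The group $V=V^1_0\cdots V^p_0V_H$ is the unipotent radical of a parabolic subgroup of $G$ with Levi factor $L$.

**Proposition 3.9.** *There is a $T$-equivariant automorphism $(v,y)\mapsto(v',y')$ of $V\times\mathcal S$ such that $v\mu(y)v^{-1}=\mu(y')v'$.*

*Proof.* Put $V_{(i)}=V^{i+1}_0\cdots V^p_0V_H\subset H_i$ and $\mu_i=h\mathbf S^p\cdots\mathbf S^{i+1}$. The map $\mu_i$ takes values in $H_ih_0$. We prove the statement for $V_{(i)}$ and $\mu_i$ by descending induction on $i$.

For $i=p$, take $y'=h$ and $v'=h^{-1}vhv^{-1}$. This map is injective, because $h$ has trivial centralizer in $V_H$.

For the passage from $i$ to $i-1$, write $v=v_0v_1$ with $v_0\in V^i_0$ and $v_1\in V_{(i)}$. By induction, $v_1\mu_i(y)v_1^{-1}=\mu_i(y')v_1'$. Call this element $\hat h$. Applying Lemma 3.8 to $\hat h$, we obtain
$$
\begin{aligned}
v\,\mu_i(y)\mathbf S^i\,v^{-1}&=v_0\,\hat h\,(v_1\mathbf S^iv_1^{-1})\,v_0^{-1}\\
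&=\hat h\,\widetilde{\mathbf S}^i\,v_0'\\
&=\mu_i(y')\,(v_1'\widetilde{\mathbf S}^iv_1'^{-1})\,v_1'v_0'.
\end{aligned}
$$
Conjugation by $v_1$ and by $v_1'$ preserves $\mathbb S^i$. Each of these substitutions is therefore a $T$-equivariant automorphism. ∎

## 4. Cellular decompositions

### 4.1. Words and folding

Choose root homomorphisms $x_\alpha\colon\mathbb G_a\to G$ such that $x_\alpha$ and $x_{-\alpha}$ come from a homomorphism $\mathrm{SL}_2\to G$. For $c\ne0$ we then have
$$x_\alpha(c)=x_{-\alpha}(c^{-1})\,n_\alpha(c)\,x_{-\alpha}(c^{-1}).\tag{4.1}$$
The elements $n_\alpha(c)\in N_G(T)$ lift the reflection $s_\alpha$, and they form one $T$-conjugacy class.

**Definition 4.1.** Let $Z=A\times\mathbb A^\sigma\times\mathbb A^\ell$ be a product of $T$-varieties. We assume that $A$ is isomorphic to a torus as a variety, and that $T$ scales the affine coordinates by characters.

A *word* on $Z$ is a product $\lambda=\lambda_1\cdots\lambda_n$, together with chambers $\Pi_0,\dots,\Pi_n$. The *letters* $\lambda_j\colon Z\to G$ are morphisms, equivariant for conjugation by $T$, and each is of one of the following kinds.

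- *Passive:* $\Pi_j=\Pi_{j-1}$, and $\lambda_j$ takes values in $U_{\Pi_j}$.
- *Monomial:* $\lambda_j$ factors through $A$ and takes values in a single coset $w\in N_G(T)/T$, and $\Pi_j=w^{-1}\Pi_{j-1}$.
- *Active:* $\lambda_j=x_\alpha(c)$ for a simple root $\alpha$ of $\Pi_{j-1}$, and $\Pi_j=s_\alpha\Pi_{j-1}$. Here $c$ is a coordinate of $\mathbb A^\ell$ on which $\lambda_1,\dots,\lambda_{j-1}$ do not depend.

Each coordinate of $\mathbb A^\ell$ must belong to exactly one active letter. We say that $\lambda$ goes from $\Pi_0$ to $\Pi_n$, and we define its *weight* to be $\dim A+\ell+2\sigma$.

Words in disjoint sets of variables can be concatenated when their chambers match, and their weights add. A free variable in $U(\Pi,\Pi')$ is a word from $\Pi$ to $\Pi'$ with only active letters. To see this, order its roots along a minimal gallery.

**Lemma 4.2.** *Let $\lambda$ be a word on $Z$. Then $Z$ has a filtrable decomposition into $T$-stable pieces with the following properties.*

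1. *Each piece is equivariantly isomorphic to $A\times\mathbb G_m^f\times\mathbb A^{\sigma+u}$, for some $f$ and $u$, with $T$ acting linearly on the last factor. The $f$ coordinates $c'\in\mathbb G_m$ correspond to certain active letters, which we call folded.*
2. *On this piece, $\lambda\in U_{\Pi_0}\nu U_{\Pi_n}$. Here $\nu$ is the ordered product of the monomial letters and of one element $n_\alpha(c')$ for each folded letter. The torus $T$ acts on these elements by conjugation.*
3. *If $\Pi_n=\Pi_0$ and $\nu$ takes values in $T$, then $2u+f=\ell$.*

*Proof.* We read the letters from left to right. Suppose that we have reached a piece on which $\lambda_1\cdots\lambda_{j-1}\in U_{\Pi_0}\nu U_{\Pi_{j-1}}$, and on which the remaining active coordinates are still free. Let $w\in W$ be the image of $\nu$.

A passive letter leaves $\nu$ unchanged. A monomial letter replaces $\nu$ by $\nu\lambda_j$.

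Suppose that $\lambda_j=x_\alpha(c)$ is active. The Bruhat decomposition gives a unique expression
$$\lambda_1\cdots\lambda_{j-1}=v_1\,\nu\,x_\alpha(c_0)\,v_2,$$
with $v_1\in U(\Pi_0,w\Pi_{j-1})$ and $v_2\in U_{\Pi_{j-1}}\cap U_{\Pi_j}$. The function $c_0$ is regular, and $T$ scales it by $\alpha$. It depends neither on $c$ nor on later active coordinates. We may thus replace $c$ by the coordinate $c'=c+c_0$.

The root group of $\alpha$ normalizes $U_{\Pi_{j-1}}\cap U_{\Pi_j}$. Hence
$$\lambda_1\cdots\lambda_j\in U_{\Pi_0}\,\nu\,x_\alpha(c')\,U_{\Pi_j}.$$
There are three cases.

- If $w\alpha\in\Pi_0$, then $\nu x_\alpha(c')\in U_{\Pi_0}\nu$. We keep $\nu$, retain $c'$ as an affine coordinate, and call the letter *rising*.
- If $w\alpha\notin\Pi_0$, then on the closed subset $c'=0$ we again keep $\nu$. There we call the letter *falling*.
- If $w\alpha\notin\Pi_0$, then on the open subset $c'\neq0$ equation (4.1) replaces $\nu$ by $\nu n_\alpha(c')$. There the letter is *folded*.

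This proves (1) and (2), with $u$ the number of rising letters.

For (3), follow the gallery distance from $\Pi_0$ to the chamber $w\Pi_j$, where $w$ is the image of the current value of $\nu$. It increases by one at a rising letter, decreases by one at a falling letter, and is otherwise unchanged. Under the hypothesis of (3), it starts and ends at $0$. So there are exactly $u$ falling letters. ∎

### 4.2. Poles and handles

For a local datum of Levi type, choose positive roots for $L$. Together with the roots of $V$, they form a chamber $\Pi$.

**Lemma 4.3.** *The map $\mu\colon\mathcal S\to G$ is a word from $\Pi$ to $\Pi$ of weight $\dim\mathcal S$. Its only monomial letter is $h\in\mathcal C_T$.*

*Proof.* For $t\in\mathbb R^p$, take the positive roots of $L$ and the roots of $V_H,V^1_{t_1},\dots,V^p_{t_p}$. They form a chamber $\Pi(t)$, and $\Pi=\Pi(0)$. By (3.3) and Definition 3.3(1), we have $h^{-1}\Pi=\Pi(2\pi,\dots,2\pi)$.

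Lowering $t_i$ from $\theta_{j+1}$ to $\theta_j$ changes a chamber $\Pi'$ into a chamber $\Pi''$. By (3.4), we have $U(\Pi',\Pi'')=\operatorname{Sto}^i_{\theta_j}$. Thus the factors following $h$ in (3.2) consist of active letters, and they lead back to $\Pi(\theta_1,\dots,\theta_1)=\Pi$. ∎

Now fix a chamber $\Pi_0$, and put $U=U_{\Pi_0}$ and $B=TU$.

**Lemma 4.4.** *The variety $\mathcal A$ has a filtrable decomposition into $T$-stable pieces, on each of which $\mu$ is a word from $\Pi_0$ to $\Pi_0$ of weight $\dim\mathcal A$. This word has one monomial letter, which identifies the factor $A$ with a $T$-conjugacy class in $N_G(T)$.*

*Proof.* Take the preimages of the $B$-orbits under $\mathcal A=G\times^L\mathcal S\to G/LV$. They are indexed by the $w\in W$ which send the positive roots of $L$ into $\Pi_0$. For a lift $\dot w$, the corresponding piece is parametrized isomorphically by
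$$U(\Pi_0,w\Pi)\times V\times\mathcal S\longrightarrow\mathcal A,\qquad(u_1,v,y)\longmapsto[u_1\dot wv,y].$$
Pass to the coordinates $(v',y')$ of Proposition 3.9. Write $\dot wv'\dot w^{-1}=u_2u_3$, with $u_2\in U(w\Pi,\Pi_0)$ and $u_3\in U\cap\dot wV\dot w^{-1}$. Then
$$\mu=u_1\cdot\big(\dot w\mu(y')\dot w^{-1}\big)\cdot u_2\cdot(u_3u_1^{-1}).$$
The first and third factors consist of active letters. The second is a word from $w\Pi$ to $w\Pi$ by Lemma 4.3. The last is a passive letter. All letters are equivariant for conjugation by $T$.

With $l=\dim U(\Pi_0,w\Pi)$, the weight is
$$\dim\mathcal S+2l+2(\dim V-l)=\dim\mathcal A.$$
∎

**Lemma 4.5.** *Let $P=Bw_1B\times Bw_2B$, and let $l_1,l_2$ be the lengths of $w_1,w_2$. Put $e=2\dim U-l_1-l_2$. There is an equivariant map $Z\to P$, isomorphic as a map of varieties to the projection $P\times\mathbb A^e\to P$, such that the commutator is a word on $Z$ from $\Pi_0$ to $\Pi_0$ of weight $2\dim G+2e$. Its monomial letters are $n_1,n_2,n_1^{-1},n_2^{-1}$, in this order, where $(n_1,n_2)\in A=\dot w_1T\times\dot w_2T$.*

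*Proof.* Let $Z=A\times U^4$, mapping to $a=u_1n_1v_1$ and $b=u_2n_2v_2$. By the Bruhat decomposition, this is a trivial $\mathbb A^e$-bundle over $P$. We have
$$aba^{-1}b^{-1}=u_1\,n_1\,(v_1u_2)\,n_2\,(v_2v_1^{-1})\,n_1^{-1}\,(u_1^{-1}v_2^{-1})\,n_2^{-1}\,u_2^{-1}.$$
The four elements $u_1$, $v_1u_2$, $v_2v_1^{-1}$ and $u_1^{-1}v_2^{-1}$ are free coordinates on $U^4$.

Each of them precedes a monomial letter, say with image $w\in W$. Factor it as $u'u''$, with $u'\in U(\Pi_0,w\Pi_0)$ and $u''\in U\cap U_{w\Pi_0}$. Then $u'$ consists of active letters, $u''$ is passive, and the monomial letter returns us to $\Pi_0$. The final factor $u_2^{-1}$ is passive.

Thus $\ell=2l_1+2l_2$ and $\sigma=4\dim U-\ell$. The weight is
$$2\dim T+8\dim U-\ell=2\dim G+2e.$$
∎

### 4.3. The global decomposition

We now take $\Pi_0$ to be the chamber of the toral puncture, so that its group $V$ is $U$. Consider
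$$Y'=\{(x,y)\in X\times\mathcal S_k:\mu(x)\mu(y)\in U\}.$$
The map $(v,x,y)\mapsto(v\cdot x,v,y)$ identifies $U\times Y$ with the variety of triples $(x,v,y)$ satisfying $\mu(x)\,v\mu(y)v^{-1}=1$. By Proposition 3.9, this equation reads $\mu(x)\mu(y')v'=1$. Eliminating $v'$ gives a $T$-equivariant isomorphism
$$U\times Y\cong Y'.\tag{4.2}$$

By Lemmas 4.3–4.5, the variety $X\times\mathcal S_k$ has a filtrable decomposition into pieces $P$ with the following property. There is an equivariant map $Z\to P$, which is a trivial $\mathbb A^e$-bundle with $e\le2g\dim U$, such that $\lambda=\mu(x)\mu(y)$ is a word on $Z$ from $\Pi_0$ to $\Pi_0$. By Lemma 3.7, its weight is
$$\dim A+\ell+2\sigma=\dim(X\times\mathcal S_k)+2e=\delta+r+2(\dim U+e).\tag{4.3}$$

Apply Lemma 4.2 to this word. On each resulting piece, the condition $\lambda\in U$ is equivalent to $\nu=1$, by the Bruhat decomposition.

**Lemma 4.6.** *If $\nu\colon A\times\mathbb G_m^f\to N_G(T)$ takes the value $1$, then its image is $T'$.*

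*Proof.* The source is connected, and the image of $\lambda$ in $G/G'$ is constant. So $\nu$ takes values in $T'$. A morphism between tori is a translate of a homomorphism, so the image is a subtorus.

Suppose that this subtorus is proper. Choose a nonzero cocharacter $\xi$ of $T'$ orthogonal to it, for a $W$-invariant rational inner product. Write $\nu=\nu_1\cdots\nu_q$ as in Lemma 4.2(2). Let $\bar\nu_j\in W$ be the image of $\nu_j$, and put
$$\xi_j=(\bar\nu_1\cdots\bar\nu_j)^{-1}\xi.$$
Inserting $t\in T$ after $\nu_j$ multiplies $\nu$ by $(\bar\nu_1\cdots\bar\nu_j)(t)$. Infinitesimally, inserting $\tau\in\operatorname{Lie}T$ there contributes $(\xi_j,\tau)$ to the pairing with $\xi$.

Suppose that $\nu_j$ comes from a puncture or a folded letter. Then it runs through a $T$-conjugacy class, independently of the other factors. Conjugating it gives $(\xi_{j-1}-\xi_j,\tau)=0$ for all $\tau$. Hence $\xi_j=\xi_{j-1}$.

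The remaining factors are the letters $n_1,n_2,n_1^{-1},n_2^{-1}$ of the handles. Within one handle they are separated only by folded letters. The successive values of $\xi_j$ along the handle are therefore
$$\eta_0,\quad\eta_1=w_1^{-1}\eta_0,\quad\eta_2=w_2^{-1}\eta_1,\quad\eta_3=w_1\eta_2,\quad\eta_4=w_2\eta_3.$$
Replacing $n_1$ by $tn_1$ gives $\eta_0=\eta_3$. Replacing $n_2$ by $tn_2$ gives $\eta_1=\eta_4$. Applying $w_1^{-1}$ to the first equality and $w_2^{-1}$ to the second, we get $\eta_1=\eta_2=\eta_3$. So all five values agree.

It follows that $\xi_j=\xi$ for every $j$, and so every $\bar\nu_j$ fixes $\xi$. Hence $\xi(\mathbb G_m)$ acts trivially on $A\times\mathbb G_m^f$. Take a point of the piece with $\nu=1$ and with all affine coordinates zero. It is fixed by $\xi(\mathbb G_m)$, and so is its image in $Y$ under (4.2). This contradicts genericity. ∎

**Theorem 4.7.** *Let $m=(2g+1)\dim U$. Then $Y\times\mathbb A^m$ has a filtrable decomposition into cells $\mathbb G_m^a\times\mathbb A^b$ with $a+2b=\delta+2m$. The image in $Y$ of each cell is $T$-stable.*

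*Proof.* For each piece $P$, Lemma 4.2 gives a filtrable decomposition of $(Y'\cap P)\times\mathbb A^e$ into the $T$-stable varieties
$$\nu^{-1}(1)\times\mathbb A^{\sigma+u}.$$
We discard the empty ones. By Lemma 4.6, each remaining $\nu^{-1}(1)$ is a finite disjoint union of tori of dimension $a=\dim A+f-r$. Lemma 4.2(3) and (4.3) give
$$a+2(\sigma+u)=\dim A+\ell+2\sigma-r=\delta+2(\dim U+e).$$
Take connected components, and multiply them by $\mathbb A^{2g\dim U-e}$. As $P$ varies, we obtain the required decomposition of $Y'\times\mathbb A^{2g\dim U}$. By (4.2), this variety is $Y\times\mathbb A^m$. The last claim holds because $T$ is connected and the maps to $Y$ are equivariant. ∎

**Example 4.8.** Let $G=\mathrm{SL}_2$, $g=0$, $k=1$ and $Q=\operatorname{diag}(1,-1)z^{-5/2}$. This is the case of the first Painlevé equation, and $\delta=3$.

The word has one monomial letter and five active letters. On a nonempty cell the first active letter rises and the last one falls. The middle three are either all folded, or consist of one fold together with a fall immediately followed by a rise. So $Y\times\mathbb A^1$ is the union of $\mathbb G_m^3\times\mathbb A^1$ and two copies of $\mathbb G_m\times\mathbb A^2$.

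## 5. The boundary of a wild character variety

We keep Assumption 3.6. Let $Y^\circ$ be a connected component of $Y$. Then $\mathcal M^\circ=[Y^\circ/\overline T]$ is a connected component of $\mathcal M$, and every component has this form. Its coarse space $M^\circ$ is normal and affine, of dimension $d=\delta-r$. By Theorem 4.7, Proposition 2.3 applies to $Y^\circ$.

### 5.1. The dense torus

**Theorem 5.1.** *The variety $M^\circ$ contains a dense open subvariety isomorphic to $\mathbb G_m^d$. The invariant volume form $\Omega_0$ on this torus has no pole along any divisor of $M^\circ$.*

*Proof.* Let $Y_0\cong\mathbb G_m^\delta$ be the open torus of Proposition 2.3, and let $\Omega$ be its volume form. By Theorem 4.7, $Y_0$ is stable under $\overline T$. A connected group acts on a torus by translations, and here the kernel of the action is finite. Since $q\colon Y^\circ\to M^\circ$ is a geometric quotient, $q(Y_0)=Y_0/\overline T$ is an open torus of dimension $d$.

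Up to a scalar, $q^*\Omega_0$ is the contraction of $\Omega$ with a basis of the vector fields coming from $\operatorname{Lie}\overline T$. It is therefore regular on $Y^\circ$.

Suppose that $\Omega_0$ has a pole along a prime divisor $F\subset M^\circ$. This pole is simple, since $\Omega_0$ is logarithmic. Choose a divisor $F'\subset q^{-1}(F)$ dominating $F$. The residue of $q^*\Omega_0$ along $F'$ is a positive multiple of the pullback of the residue along $F$. It is thus nonzero, a contradiction. ∎

### 5.2. The homotopy type

**Theorem 5.2.** *The complex $\mathbb D\partial\mathcal M^\circ$ is homotopy equivalent to $S^{d-1}$.*

*Proof.* By Proposition 2.3, $\mathbb D\partial Y^\circ$ has the integral cohomology of $S^{\delta-1}$. By Lemma 2.4, it is homotopy equivalent to the $r$-fold suspension of $\mathbb D\partial\mathcal M^\circ$. So the finite complex $\mathbb D\partial\mathcal M^\circ$ has the integral cohomology of $S^{d-1}$, and hence also its integral homology.

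If $d\le2$, the complex has dimension at most $1$, and the claim follows.

Let $d\ge3$. Then the complex is connected. By Theorem 5.1, $\pi_1(M^\circ_{\mathrm{reg}})$ is a quotient of $\mathbb Z^d$. By Lemma 2.5, $\pi_1(\mathbb D\partial\mathcal M^\circ)$ is therefore abelian. It equals the first homology group, which vanishes. We conclude by the theorems of Hurewicz and Whitehead. ∎

**Corollary 5.3.** *Let $(\overline M,\Delta)$ be a projective dlt pair with $\Delta$ reduced, $\overline M\setminus\Delta=M^\circ$ and $K_{\overline M}+\Delta\sim_{\mathbb Q}0$. Then the dual complex of $\Delta$ is PL homeomorphic to $S^{d-1}$.*

*Proof.* The form $\Omega_0$ has at most simple poles, and by Theorem 5.1 they lie in $\Delta$. The divisor $\operatorname{div}(\Omega_0)+\Delta$ is thus effective. It is $\mathbb Q$-linearly trivial, so it is zero.

The same form trivializes the log canonical bundle of $\mathbb P^d$ with its toric boundary. The two pairs are therefore crepant birational. Crepant birational projective dlt pairs have PL homeomorphic dual complexes [dFKX, Proposition 11]. For $\mathbb P^d$, this complex is the boundary of a $d$-simplex. ∎
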